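\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
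\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\| #1\|}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\dv}{\operatorname{div}_0}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\allowdisplaybreaks

\title[The potential--density map of TDDFT for atoms and molecules]{A one-to-one map between potentials and densities in time-dependent density functional theory for atoms and molecules}
\author{Claude}
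\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ electrons in $\R^3$, with Coulomb repulsion and point nuclei, driven out of an eigenstate by a time-dependent potential. We construct a Banach space of potentials and a Banach space of densities, both independent of the interaction, such that the potential-to-density map is a real-analytic diffeomorphism from the set of all potentials whose density stays positive onto an open set. The length of the time interval and the size of the potential are arbitrary. The potentials are locally square integrable in space and of Gevrey class in time. It follows that the exact Kohn--Sham potential exists in the whole space, for short times in strong fields and for any given time in weak fields. The eigenstate has to satisfy a condition at infinity. We verify it for the ground states of two-electron molecules, of atoms with any $N$ and large nuclear charge, and of all atoms whose density decays more slowly than at the double-ionization rate.
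\end{abstract}
\maketitle

\section{Introduction}

Time-dependent density functional theory (TDDFT) rests on two statements. The first, due to Runge and Gross \cite{RG84}, says that for a fixed initial state the external potential and the one-particle density determine each other. The second, due to van Leeuwen \cite{vL99}, says that the density of interacting electrons is also that of non-interacting electrons in a suitable Kohn--Sham potential. Both were derived by Taylor expansion in time, which is not legitimate in the presence of Coulomb singularities \cite{MTWB10,FLLS16}.

Lauritsen, Lewin, and Oldenburg recently solved the inverse problem for short times on the torus, with Coulomb repulsion. They first treated densities that are analytic in space \cite{LLO26a,LLO26b} and then densities of finite Sobolev regularity \cite{LLO26c}. Three obstacles remain between these results and the theory used for atoms and molecules. First, as stressed in \cite[Sec.~2]{LLO26c}, TDDFT requires a space of potentials and a space of densities that correspond exactly to each other. In the Sobolev theory the direct and inverse problems do not match, and in the analytic theory part of the radius of analyticity is lost in each direction. For some natural choices of spaces the attainable densities even form a meagre set \cite{Lam21}. Second, point nuclei are excluded, see \cite[Rem.~2.10]{LLO26a}. Third, the density has to be bounded away from zero, which rules out $\R^3$.

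Here we remove the three obstacles together, at the price of starting from an eigenstate and of a Gevrey condition in time. Theorem~\ref{thm.main} states that the potential-to-density map is a real-analytic diffeomorphism between open subsets of two Banach spaces which do not depend on the interaction. The exchange-correlation potential is then a well-defined analytic and causal functional, and the Kohn--Sham equations are exact (Corollary~\ref{cor.KS}). This holds without any unproved hypothesis for helium, for the hydrogen molecule, and for highly charged ions with any number of electrons (Proposition~\ref{prop.regular}). For comparison, a local diffeomorphism theorem for the static non-interacting problem on a compact manifold was recently obtained in \cite{SL26}.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec.main} contains the statements and a description of the method. The main theorem and its corollaries are proved in Section~\ref{sec.proof}. In Section~\ref{sec.ground} we check our assumption for ground states.

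\section{Main results}\label{sec.main}

Let $N\geq2$. Wavefunctions belong to $\bigwedge^NL^2(\R^3;\C^2)\otimes\C^d$. No operator acts on the last factor, which only serves to include mixed states of finite rank; pure states correspond to $d=1$. We write $x=x_1$ and $Y=(x_2,\dots,x_N)$ and regard a wavefunction as a function of $x$ with values in
\[
\gh=\C^2\otimes\bigwedge\nolimits^{N-1}L^2(\R^3;\C^2)\otimes\C^d .
\]
The norm and scalar product of $\gh$ are denoted by $|\cdot|$ and $(\cdot,\cdot)$, the latter being antilinear in the first argument. Thus the density is $\rho_\Psi(x)=N|\Psi(x)|^2$. The symbols $\nabla$ and $\Delta$ without index refer to $x$. The Hamiltonian is
\[
\cH_V=\sum_{j=1}^N\big(-\Delta_{x_j}+V_0(x_j)+V(x_j)\big)+\lambda\sum_{1\leq j<k\leq N}\frac1{|x_j-x_k|},\qquad\lambda\geq0 .
\]
The static potential $V_0$ is real and uniformly locally square integrable, which allows point nuclei. We fix a normalized eigenstate, $\cH_0\Psi_0=E\Psi_0$, with density $\rho_0$, and consider solutions $\Psi\in C^0((-\infty,T);H^2)\cap C^1((-\infty,T);L^2)$ of
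\begin{equation}\label{eq.SE}
i\partial_t\Psi(t)=\cH_{V(t)}\Psi(t),\qquad\lim_{t\to-\infty}\norm{\Psi(t)-e^{-iEt}\Psi_0}_2=0 .
\end{equation}
When $V(t)=0$ for $t\leq0$, this is the usual Cauchy problem with $\Psi(0)=\Psi_0$.

\begin{notation}[Sobolev spaces with decay]
Let $\jp x=(1+|x|^2)^{1/2}$ and let $\chi_y=\chi(\cdot-y)$, $y\in\Z^3$, be a partition of unity with $\chi\in C_c^\infty(\R^3)$. We denote by $H^{s,a}$ the space with norm
\[
\norm f_{s,a}=\sup_{y\in\Z^3}\jp y^a\norm{\chi_y(x)f}_{H^s}.
\]
The same notation is used for one-body and many-body functions. In the latter case $H^s$ involves all $3N$ variables, but only $x$ is localized. For a space $B$ of one-body functions, $B^\perp$ is the subspace on which $\int\rho_0f=0$.
\end{notation}

\begin{assumption}[Regular eigenstate]\label{ass}
We assume that $\rho_0>0$ on $\R^3$ and set
\[
\Phi_0(x)=\frac{\Psi_0(x)}{|\Psi_0(x)|},\qquad\theta(x,Y)=1+\sum_{j=2}^N\frac{\jp x^{3/4}}{\jp{x-x_j}} .
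\]
We further assume that, for some $\kappa>0$,
\begin{equation}\label{eq.regular}
\nabla\big(\log\rho_0+2\kappa\jp x\big)\in H^{1,3/4},\qquad\nabla\Phi_0\in H^{1,3/4},\qquad\theta\Phi_0\in H^{2,0}.
\end{equation}
Such an eigenstate is called \emph{regular}.
\end{assumption}

Since $\Psi_0\in H^2$, the conditions \eqref{eq.regular} only concern large $|x|$. They say that the density decays at the same exponential rate in all directions, that the state of the other electrons depends little on the position of a distant one, and that they do not follow it. We put
\[
\dv F=\rho_0^{-1}\nabla\cdot(\rho_0F),\qquad L=-\dv\nabla .
\]

\begin{definition}[Spaces of potentials and densities]
Fix $7/8<\beta<1$, $\sigma\geq1$, and $T\in\R$.
\begin{itemize}[leftmargin=*]
\item In the space variable we use $\sD=(H^{2,5/4})^\perp$, $\sF=(H^{-2,5/4})^\perp$, and, with its natural norm,
\[
\sV=\big\{v\in H^{0,0}\ :\ \nabla v\in H^{-1,3/4},\ \ -\Delta v+2\kappa\nabla\jp x\cdot\nabla v\in H^{-2,5/4}\big\}.
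\]
\item Let $\Omega=\{z\in\C:\Re z>\sigma|z|^\beta\}$. For a complex Banach space $B$, let $\cA_T(B)$ be the space of functions
\begin{equation}\label{eq.A}
f(t)=\int_\Omega e^{z(t-T)}\hat f(z)\,\rd^2z,\qquad t\leq T,\qquad\hat f\in L^1(\Omega;B),
\end{equation}
where $\rd^2z$ is the area measure. The norm of $f$ is the infimum of $\norm{\hat f}_{L^1}$ over all such representations.
\item The space of potentials is
\[
\boxed{\cX_T=\big\{V\in\cA_T(\sV^\perp)\ :\ V\text{ is real}\big\}.}
\]
\item Densities are written as $\rho=\rho_0(1+m)$. Among the real $m\in C^2((-\infty,T);\sD)$ for which $m$ and $\partial_tm$ tend to zero as $t\to-\infty$, we single out
\[
\boxed{\cD_T=\big\{m\ :\ \norm m_{\cD_T}:=\norm{(\partial_t^2+L^2)m}_{\cA_T(\sF)}<\infty\big\}.}
\]
\end{itemize}
\end{definition}

Both $\cX_T$ and $\cD_T$ are Banach spaces, and they depend on the physical system only through $\rho_0$. The condition $\int\rho_0V=0$ fixes the additive constant in the potential.

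Recall that $f$ is \emph{Gevrey of order $s$} if $\norm{\partial_t^jf}\leq C^{j+1}(j!)^s$ on compact time intervals. The elements of $\cA_T(B)$ are Gevrey of order $1/\beta$ for $t<T$. Conversely, $\cA_T(B)$ contains all Gevrey functions on $\R$ of smaller order that vanish for $t\leq0$, as well as Gaussian pulses (Lemma~\ref{lem.time}). In particular, potentials may be switched on and off, and need not be determined by their Taylor series. The space $\sV$ contains the Coulomb potentials $|x-R|^{-1}$ and every $v\in L^2_{\rm loc}$ that is $O(|x|^{-5/4})$ at infinity.

\begin{theorem}[The one-to-one map]\label{thm.main}
Let $\Psi_0$ be a regular eigenstate and let $7/8<\beta<1$. There is $\sigma_0$ such that the following holds for all $\sigma\geq\sigma_0$ and all $T\in\R$.
\begin{enumerate}[(i),leftmargin=*]
\item For every $V\in\cX_T$, equation \eqref{eq.SE} has a unique solution. The function $m_V=\rho_\Psi/\rho_0-1$ is continuous on $(-\infty,T]\times\R^3$ and belongs to $\cD_T$. The map $V\mapsto m_V$ is real-analytic from $\cX_T$ to $\cD_T$.
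\item The set
\[
\cU_T=\big\{V\in\cX_T\ :\ \rho_\Psi>0\text{ on }(-\infty,T]\times\R^3\big\}
\]
is open and contains $0$. The map $V\mapsto m_V$ is a bijection from $\cU_T$ onto an open set $\cO_T\subset\cD_T$, and its inverse $m\mapsto V[m]$ is real-analytic.
\item The inverse is causal: if $m_1,m_2\in\cO_T$ agree for $t\leq t_0$, then so do $V[m_1]$ and $V[m_2]$.
\end{enumerate}
\end{theorem}

For short times the correspondence can be stated without the spaces $\cA_T$.

\begin{corollary}[The inverse problem]\label{cor.inverse}
Let $\Psi_0$ be regular, $1<s<8/7$, and $T>0$. Denote by $G^s_T(B)$ the set of real Gevrey functions of order $s$ from $(-\infty,T)$ to $B$ that vanish for $t\leq0$. For every $m\in G^s_T(\sD)$ there are $0<T'\leq T$ and a unique $V\in G^s_{T'}(\sV^\perp)$ such that $\rho_\Psi=\rho_0(1+m)$ for $t<T'$. Conversely, for every $V\in G^s_T(\sV^\perp)$ there is $0<T'\leq T$ such that $m_V\in G^s_{T'}(\sD)$.
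\end{corollary}

Next we apply the theorem to two systems at once, with a common $\sigma$. The superscript ${\rm KS}$ refers to the non-interacting one.

\begin{corollary}[Exact Kohn--Sham equations]\label{cor.KS}
Let $\Psi_0$ and $\Psi_0^{\rm KS}$ be regular eigenstates with the same density, for $(V_0,\lambda=1)$ and $(V_0^{\rm KS},\lambda=0)$ respectively. Then
\[
V_{\rm Hxc}[m]=V_0^{\rm KS}+V^{\rm KS}[m]-V_0-V[m]
\]
is a real-analytic causal functional on the open neighborhood $\cO=\cO_T\cap\cO_T^{\rm KS}$ of zero. Let $V\in\cX_T$ be such that $m_V\in\cO$. Then $m_V$ is the unique $m\in\cO$ for which non-interacting electrons, starting from $\Psi_0^{\rm KS}$ and moving in the total potential $V_0+V+V_{\rm Hxc}[m]$, have the density $\rho_0(1+m)$.

The condition $m_V\in\cO$ holds for any $T$ if $V$ is small in $\cX_T$. It holds for small $T>0$ if $V$ is Gevrey of order $1/\beta$ and vanishes for $t\leq0$, whatever its size.
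\end{corollary}

Finally, we give examples. Let
\begin{equation}\label{eq.molecule}
V_0(x)=-\sum_{k=1}^M\frac{Z_k}{|x-R_k|},\qquad Z_k>0,\qquad Z=\sum_{k=1}^MZ_k>N-1,\qquad\lambda=1 .
\end{equation}
Let $E_k$ be the ground state energy with $k$ electrons, $E_0=0$, and $I=E_{N-1}-E_N$. By the \emph{atomic case} we mean that $V_0=-Z/|x|$ and that $\rho_0$ is radial. The latter is automatic if the ground state is non-degenerate up to spin, and always holds for the equal-weight mixture of all ground states.

\begin{proposition}[Regular ground states]\label{prop.regular}
A ground state $\Psi_0$ for \eqref{eq.molecule} is regular in each of the following situations:
\begin{enumerate}[(a),leftmargin=*]
\item $N=2$;
\item $\rho_0(x)\geq c\jp x^{(Z-N+1)/\sqrt I-2}e^{-2\sqrt I|x|}$ on $\R^3$, for some $c>0$;
\item the atomic case, if $\limsup_{|x|\to\infty}|x|^{-1}\log\rho_0(x)>-2\sqrt{E_{N-2}-E_N}$;
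\item the atomic case, if $Z$ exceeds a constant depending only on $N$.
\end{enumerate}
In cases (a), (c), and (d) there are a potential $V_0^{\rm KS}$ and a Slater determinant $\Psi_0^{\rm KS}$ as required in Corollary~\ref{cor.KS}.
\end{proposition}

\begin{remark}[On the conditions (b) and (c)]
The bound (b) is the reverse of the upper bound of \cite{AHHM81}, where it was also shown to hold for helium-like atoms. It is expected to fail for molecules whose highest occupied orbital has an unbounded nodal surface \cite{GGB16}. In (c), the left side is expected to be $-2\sqrt I$, or the rate given by an excited bound state of the ion if a selection rule applies; see \cite{Got26} for what is known. We therefore expect (c) to hold for all atoms, but we do not prove it for neutral atoms with $N\geq3$.
\end{remark}

\begin{remark}[Limitations]
The nuclei do not move, and potentials that grow at infinity, such as uniform electric fields, are not in $\sV$. We do not claim that $\cO_T$ contains all positive densities. For $N\geq3$, the determinant $\Psi_0^{\rm KS}$ of Proposition~\ref{prop.regular} is an eigenstate but need not be a ground state. Corollary~\ref{cor.KS} applies equally to the Kohn--Sham ground state whenever it exists and is regular.
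\end{remark}

\begin{remark}[The torus]
The proof of Theorem~\ref{thm.main} also works on the three-dimensional torus with the periodic Coulomb interaction. One drops all decay indices, sets $\theta=1$ and $\sV=L^2$, and takes $L_*=1-\Delta$ in Lemma~\ref{lem.elliptic}. Assumption~\ref{ass} then reduces to $\rho_0>0$. The result does not contain that of \cite{LLO26c}, which needs only two time derivatives and allows non-stationary initial states.
\end{remark}

\begin{remark}[Regularity in time]
The exponent $8/7$ is not meant to be optimal. The following heuristic suggests, however, that some Gevrey condition is unavoidable in $\R^3$. An electron found at a large distance $r$ at time $t$ has absorbed a frequency $\omega\approx(r/2t)^2$. For $\rho_\Psi/\rho_0$ to remain bounded, the amplitude of this process has to decay like $e^{-c\sqrt\omega}$.
\end{remark}

\subsection{Ideas of the proof}

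We divide the wavefunction by $|\Psi_0(x)|$, as in the conditional amplitude formalism of \cite{Hun75}. In the force-balance equation of \cite{vL99}, the nuclear potential can then be eliminated by using the stationarity of $\Psi_0$. What remains has the form
\[
(\partial_t^2+L^2)m=-2LV+\dv(\,\cdots),
\]
where the dots are, apart from milder terms, the divergence of an expression quadratic in the first derivatives of the wavefunction. This way of isolating the fourth derivatives is the key observation of \cite{LLO26a}. We add three ingredients.

\begin{enumerate}[1.,leftmargin=*]
\item For $z\in\Omega$, the resolvent $(z+i(\cH_0-E))^{-1}$ gains $7/4$ derivatives, has small norm, and has a kernel that decays faster than $\sqrt{\rho_0}$. The gain compensates the loss of derivatives without ever using more than $H^2$ regularity, so that cusps are harmless. The decay keeps $\rho_\Psi/\rho_0$ bounded. Since $\Omega$ is stable under addition, these stationary estimates suffice for the nonlinear problem. Regions such as $\Omega$ are classical for linear Cauchy problems in Gevrey classes \cite{Cha71,Bea72}.
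\item The operator $L$ has a drift of order one at infinity, so that its inverse loses decay. A source of order $|x|^{-5/4}$ only gives a force of order $|x|^{-3/4}$. We show that the gradient of the divided wavefunction decays at the same rate as the force. It enters quadratically, which restores the lost decay.
\item To treat large potentials we use a Wiener lemma in $\cA_T$ and the fact that products increase $\Re z$. Global injectivity follows from local injectivity by translating in time.
\end{enumerate}

\section{Proof of the main theorem}\label{sec.proof}

Assumption~\ref{ass} is in force throughout this section. By translation in time we may take $T=0$, and we then omit this index. Constants denoted by $C$ do not depend on $\sigma$.

\subsection{Preliminaries}

We recall the Sobolev product rules in $\R^3$, which also hold for functions with values in a Hilbert space. Let $s_0\in\{7/4,2\}$ and $0\leq s\leq s_0$, and let $g$ be a function of $x$ only. Then
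\begin{equation}\label{eq.products}
\begin{gathered}
\norm{g\phi}_{H^{\pm s}}\leq C\norm g_{H^{s_0}}\norm\phi_{H^{\pm s}},\qquad\norm{(\phi,\psi)}_{H^s}\leq C\norm\phi_{H^{s_0}}\norm\psi_{H^s},\\
\norm{g\phi}_{H^{-s}}\leq C\norm g_{H^{-s}}\norm\phi_{H^{s_0}} .
\end{gathered}
\end{equation}
The bounds with negative exponents follow by duality, as does the one-body rule $H^1\cdot H^{-1}\subset H^{-7/4}$. Since $H^{7/4}(\R^3)\subset L^\infty$ and $H^{3/4}(\R^3)\subset L^4$, we also have, for every $j$,
\begin{equation}\label{eq.potential}
\norm{v(x_j)\phi}_2\leq C\norm v_{0,0}\norm\phi_{H^{7/4}},\qquad\norm{v(x_j)\phi}_{H^{-3/4}}\leq C\norm v_{0,0}\norm\phi_{H^{3/4}} .
\end{equation}
All these rules carry over to the spaces $H^{s,a}$, where the decay rates in $x$ add up.

Let $w(x)=|\Psi_0(x)|$ and $b=\nabla\log\rho_0$, so that $L=-\Delta-b\cdot\nabla$. By the first condition in \eqref{eq.regular} and Morrey's inequality, $\log\rho_0-\log\rho_0(y)$ is bounded in $H^2$ on balls of fixed radius around $y$, uniformly in $y$. Hence, for $|k|\leq2$ and $y,y'\in\Z^3$,
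\begin{equation}\label{eq.w}
\norm{\chi_yw^k}_{H^2}\leq Cw(y)^k,\qquad w(y)\leq e^{C|y-y'|}w(y').
\end{equation}
Moreover, $\log w=-\kappa|x|+O(\jp x^{1/4})$. It follows that $wH^{s,0}\subset H^s$ for $|s|\leq2$, that $\Delta w/w\in H^{0,0}$, and that $\dv$ maps $H^{s,a}$ to $(H^{s-1,a})^\perp$ for $-1\leq s\leq2$ and $a\geq0$.

\begin{notation}[Further notation]
We write $\Psi(t)=e^{-iEt}w\,\Phi(t)$, so that $\rho_\Psi/\rho_0=|\Phi|^2$. The Schr\"odinger equation becomes
\begin{equation}\label{eq.Phi}
i\partial_t\Phi=(\tilde\cH+\cM_V)\Phi,\qquad\tilde\cH=w^{-1}(\cH_0-E)w,\qquad\cM_V=\sum_{j=1}^NV(x_j).
\end{equation}
If $H'_V$ is the Hamiltonian of the particles $2,\dots,N$, acting in $\gh$, then
\begin{equation}\label{eq.split}
\begin{gathered}
\tilde\cH+\cM_V=L+U(x)+V(x)+W+H'_V,\\
U=V_0-E-\frac{\Delta w}w,\qquad W=\sum_{j=2}^N\frac\lambda{|x-x_j|}.
\end{gathered}
\end{equation}
Wavefunctions and source terms are measured in the spaces $\sW\subset\sS$ with norms
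\[
\norm\phi_\sW=\norm{\theta\phi}_{7/4,0}+\norm{\nabla\phi}_{3/4,3/4},\qquad\norm f_\sS=\norm{\theta f}_{0,0}+\norm{\nabla f}_{-1,3/4}.
\]
\end{notation}

Note that $\Phi_0\in\sW$ and that all derivatives of $\log\theta$ are bounded. The weight $\theta$ is used through the following consequence of $\jp x^{3/4}\leq\theta\,(1+|x-x_j|)$ and Hardy's inequality in $x_j$:
\begin{equation}\label{eq.Hardy}
\jp x^{3/4}\,\Big|\frac{\phi(x)}{|x-x_j|}\Big|\leq|(\theta\phi)(x)|+2|\nabla_{x_j}(\theta\phi)(x)|,\qquad j\geq2 .
\end{equation}

\subsection{The elliptic operator}

The next lemma only uses the first condition in \eqref{eq.regular}.

\begin{lemma}[Invertibility of $L_n$]\label{lem.elliptic}
Let $n=1+m>0$ with $m\in H^{7/4,5/4}$, and let $L_nv=-\dv(n\nabla v)$. Then the only solutions of $L_nv=0$ in $H^{0,0}$ are the constants, and $L_n$ is an isomorphism from $\sV^\perp$ onto $\sF$.
\end{lemma}

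\begin{proof}
\underline{The kernel:} Let $\rho=n\rho_0$, so that $\nabla\rho\in L^4_{\rm loc}$. The equation reads $\Delta(\rho v)=\nabla\cdot(v\nabla\rho)$. By interior $W^{1,p}$ estimates and Sobolev's inequality, $v$ belongs successively to $L^{12/5}_{\rm loc}$, $L^3_{\rm loc}$, $L^4_{\rm loc}$, and $H^1_{\rm loc}$. The estimates are uniform on unit balls by \eqref{eq.w}. Thus $v\in H^{1,0}$, and testing with $v$ gives $\int\rho|\nabla v|^2=0$.

\smallskip\noindent
\underline{A model operator:} Let $w_*$ be smooth, positive, and equal to $e^{-\kappa|x|}/|x|$ for $|x|\geq1$. Put
\[
L_*=w_*^{-1}(-\Delta+\kappa^2)w_*=-\Delta-b_*\cdot\nabla+c_* .
\]
Here $c_*\in C_c^\infty$, and $b_*+2\kappa\nabla\jp x$ is $O(\jp x^{-1})$ together with its derivatives. So $L_*:\sV\to H^{-2,5/4}$ is bounded. It is injective since $w_*v\in L^2$. We claim that it is onto.

We have $H^{0,5/4}\subset\sV$, and $L_*(1-\Delta)^{-1}-1$ maps $H^{s,5/4}$ to $H^{s+1,5/4}$ for all $s$. Using this four times, we are reduced to solving $L_*v=f$ with $|f|\leq\jp x^{-5/4}$. We take
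\[
v(x)=\int k(x,y)f(y)\,\rd y,\qquad k(x,y)=\frac{w_*(y)}{w_*(x)}\frac{e^{-\kappa|x-y|}}{4\pi|x-y|}.
\]
Then $v$ and $\nabla v$ are locally bounded. Let $r=|x|\geq2$, $p=|y|$, $q=|x-y|$, and $\xi=p+q-r\geq0$. We have $k\leq Cr(pq)^{-1}e^{-\kappa\xi}$ and, by the law of cosines,
\[
|\nabla_x\log k|\leq\kappa\Big|\frac xr-\frac{x-y}q\Big|+\Big|\frac x{r^2}-\frac{x-y}{q^2}\Big|\leq\kappa\sqrt{\frac{2\xi p}{rq}}+\frac p{rq}.
\]
For functions of $(p,q)$ we have $\rd y=2\pi r^{-1}pq\,\rd p\,\rd q$ on the set $|r-q|\leq p\leq r+q$. Therefore $|v(x)|\leq C\iint e^{-\kappa\xi}\jp p^{-5/4}\rd p\,\rd q\leq C$ and
\[
|\nabla v(x)|\leq C\iint e^{-\kappa\xi/2}\Big(\sqrt{\frac p{rq}}+\frac p{rq}\Big)\jp p^{-5/4}\,\rd p\,\rd q .
\]
Where $p\leq r/2$ we have $q\geq r/2$, and integrating first in $q$ gives at most $Cr^{-1}\int_0^rp^{-3/4}\rd p$. Where $p\geq r/2$ the integrand is at most $Cr^{-5/4}(q^{-1/2}+q^{-1})e^{-\kappa\xi/2}$, and
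\[
\int e^{-\kappa\xi/2}\,\rd p\leq C\min(q,1)e^{-\kappa(q-r)_+}.
\]
Both regions contribute $O(r^{-3/4})$. Hence $v\in\sV$, and $L_*$ is an isomorphism.

\smallskip\noindent
\underline{Conclusion:} Let $m_R=\eta(\cdot/R)m$, with a cut-off function $0\leq\eta\leq1$ equal to $1$ on the unit ball, and let $n_R=1+m_R$. Then
\[
L_nv=\big[L_*(n_Rv)-\dv((m-m_R)\nabla v)\big]+\big[(L-L_*)(n_Rv)+\dv(v\nabla m_R)\big].
\]
Since $|n_R^{\pm1}-1|\leq C\jp x^{-5/4}$, multiplication by $n_R^{\pm1}$ is bounded on $\sV$, uniformly in $R$. The second term has norm $O(R^{-3/4})$ from $\sV$ to $H^{-2,5/4}$ by \eqref{eq.products}. So the first bracket is an isomorphism for large $R$.

The second bracket is compact. Indeed, $(b-b_*)\cdot\nabla$ maps $\sV$ to $H^{-7/4,3/2}$, which is compactly embedded in $H^{-2,5/4}$. The functions $c_*n_Rv$ and $v\nabla m_R$ have fixed compact support and are bounded in $L^{4/3}$, which is locally compactly embedded in $H^{-1}$. Thus $L_n:\sV\to H^{-2,5/4}$ is Fredholm of index zero. Its kernel consists of the constants, and its range lies in $\sF$, which has codimension one.
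\end{proof}

\subsection{The force-balance equation}

For $\Phi\in\sW$ we define the vector field
\[
G(\Phi)_\alpha=4\dv\Re(\nabla\Phi,\partial_\alpha\Phi)+2(\Phi,(\partial_\alpha W)\Phi),\qquad\alpha=1,2,3 .
\]
We denote by $G(\cdot,\cdot)$ the associated symmetric real-bilinear map, and put $G_0=G(\Phi_0)$.

\begin{lemma}[Force balance]\label{lem.force}
The maps $G:\sW\times\sW\to H^{-1,3/2}$ and $\sV\times\sW\ni(v,\phi)\mapsto\cM_v\phi\in\sS$ are bounded, and
\begin{equation}\label{eq.static}
2\nabla U=-G_0\in H^{-1,3/2}.
\end{equation}
If $\Phi$ is $C^2$ in time with values in $H^{2,0}$ and solves \eqref{eq.Phi} with a real $V(t)\in H^{0,0}$, then $m=|\Phi|^2-1$ satisfies
\begin{equation}\label{eq.force}
(\partial_t^2+L^2)m=-2LV+\dv\big(2m\nabla V+G(\Phi)-G_0-mG_0\big).
\end{equation}
\end{lemma}

\begin{proof}
By $H^{3/4}\subset L^4$ and \eqref{eq.Hardy}, the functions $|\nabla\Phi(x)|$ and $\big||x-x_j|^{-1}\Phi(x)\big|$ have $L^4$ norm at most $C\jp y^{-3/4}\norm\Phi_\sW$ on the unit ball around $y$. This gives the bound on $G$. The bound on $\cM_v\phi$ follows from $\nabla(\cM_v\phi)=(\nabla v)\phi+\cM_v\nabla\phi$, \eqref{eq.products}, and \eqref{eq.potential}.

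Let $n=|\Phi|^2$. For an operator $B$ put $\Gamma_B=4\Re(B\Phi,\nabla\Phi)-2\nabla\Re(B\Phi,\Phi)$. For the terms in \eqref{eq.split}, with $g=U+V$, we have
\[
\begin{gathered}
\Gamma_{H'_V}=0,\qquad\Gamma_g=-2n\nabla g,\qquad\Gamma_W=-2(\Phi,(\nabla W)\Phi),\\
(\Gamma_L)_\alpha=-\partial_\alpha Ln-4\dv\Re(\nabla\Phi,\partial_\alpha\Phi).
\end{gathered}
\]
For smooth compactly supported $\Phi$, the first three identities follow from Leibniz' rule and the symmetry of $H'_V$. The last one follows from
\[
2\Re(L\Phi,\Phi)=Ln+2|\nabla\Phi|^2,\qquad2\Re(L\Phi,\partial_\alpha\Phi)=-2\dv\Re(\nabla\Phi,\partial_\alpha\Phi)+\partial_\alpha|\nabla\Phi|^2 .
\]
All terms are local in $x$ and, as distributions, depend continuously on $\Phi\in H^2$. So the identities hold for $\Phi\in H^{2,0}$. Summing them, we get
\[
\Gamma_{\tilde\cH+\cM_V}=-\nabla Ln-2n\nabla(U+V)-G(\Phi).
\]
For $\Phi=\Phi_0$ and $V=0$ the left side vanishes and $n=1$, which is \eqref{eq.static}. For a solution of \eqref{eq.Phi}, the current $J=2\Im(\Phi,\nabla\Phi)$ satisfies $\partial_tn=-\dv J$ and $\partial_tJ=\Gamma_{\tilde\cH+\cM_V}$. Eliminating $J$, and then $\nabla U$ by \eqref{eq.static}, gives \eqref{eq.force}.
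\end{proof}

\subsection{Resolvent estimates}

Observe that $L=w^{-1}(-\Delta+\Delta w/w)w$ and that $\Re z>1$ on $\Omega$. For $z\in\Omega$ we define
\[
R(z)=(z+i\tilde\cH)^{-1},\qquad S(z)=(z^2+L^2)^{-1}
\]
by conjugating with $w$ the corresponding functions of the self-adjoint operators $\cH_0-E$ on $L^2(\R^3;\gh)$ and $-\Delta+\Delta w/w$ on $L^2(\R^3)$.

\begin{lemma}[Gain of derivatives]\label{lem.resolvent}
For $\sigma$ large enough, $z\in\Omega$, and $0\leq a\leq2$,
\begin{align}
\norm{R(z)}_{\sS\to\sW}+\norm{S(z)}_{H^{-2,a}\to H^{7/4,a}}&\leq C\sigma^{-1}|z|^{7/8-\beta},\label{eq.gain}\\
\norm{R(z)}_{\sS\to H^{2,0}}+\norm{S(z)}_{H^{-2,a}\to H^{2,a}}&\leq C|z| .\label{eq.gain2}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ be one of the two self-adjoint operators above. It is bounded below and has domain $H^2$, so $\norm{\jp A^{s/2}\cdot}_2$ is equivalent to the $H^s$ norm for $|s|\leq2$. For $-2\leq s\leq0$ and $0\leq\gamma\leq2$, the norm of $(z+iA)^{-1}:H^s\to H^{s+\gamma}$ is therefore bounded by a constant times
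\[
c_\gamma(z):=\sup_{\mu\in\operatorname{spec}A}\frac{\jp\mu^{\gamma/2}}{|z+i\mu|}\leq C\frac{|z|^{\gamma/2}}{\Re z}\leq C\sigma^{-1}|z|^{\gamma/2-\beta}.
\]
In addition, $c_2(z)\leq C$ if $\Im z\geq0$.

We insert weights by the method of Combes and Thomas \cite{CT73}. Let $g\geq0$ be smooth with bounded derivatives. Then $e^gAe^{-g}=A+B$, where $B$ is a first-order operator whose coefficients are bounded with all their derivatives. The norm of $B(z+iA)^{-1}$ on $H^s$ is at most $Cc_1(z)\leq C/\sigma$. For large $\sigma$ a Neumann series gives
\[
\norm{e^g(z+iA)^{-1}f}_{H^{s+\gamma}}\leq Cc_\gamma(z)\norm{e^gf}_{H^s}.
\]
(If $g$ is unbounded, apply this first to $g/(1+\varepsilon g)$ and let $\varepsilon\to0$.) We take $g=M\jp{x-y'}+k\log\theta$ with $k\in\{0,1\}$, and $k=0$ in the one-body case. This yields
\[
\norm{\chi_y\theta^k(z+iA)^{-1}\chi_{y'}f}_{H^{s+\gamma}}\leq Cc_\gamma(z)e^{-M|y-y'|}\norm{\chi_{y'}\theta^kf}_{H^s}.
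\]
Fix $M$ larger than the exponent in \eqref{eq.w}. Summing over $y'$, we obtain
\begin{equation}\label{eq.CT}
\norm{\theta^kw^{-1}(z+iA)^{-1}wf}_{s+\gamma,a}\leq Cc_\gamma(z)\norm{\theta^kf}_{s,a}.
\end{equation}
By complex conjugation, $(z-iL)^{-1}$ satisfies the same bound with $c_\gamma(\bar z)$. One of the two commuting factors in $S(z)=(z+iL)^{-1}(z-iL)^{-1}$ is thus uniformly bounded from $H^{-2,a}$ to $H^{0,a}$. Applying \eqref{eq.CT} to the other one proves the bounds on $S(z)$.

Let now $\phi=R(z)f$ with $f\in\sS$. The required bounds on $\norm{\theta\phi}_{7/4,0}$ and $\norm\phi_{2,0}$ are contained in \eqref{eq.CT}. Differentiating the equation for $\phi$ gives
\[
(z+i\tilde\cH)\partial_\alpha\phi=\partial_\alpha f+i(\partial_\alpha b)\cdot\nabla\phi-i(\partial_\alpha U)\phi-i(\partial_\alpha W)\phi .
\]
The last three terms are bounded in $H^{-1,3/4}$ by $C\norm{\theta\phi}_{7/4,0}\leq C\norm f_\sS$. For the first we use $\partial_\alpha b\in H^{0,3/4}$ and \eqref{eq.potential}, and for the second \eqref{eq.static} and \eqref{eq.products}. For the third we use $|\partial_\alpha W|\leq\lambda\sum_j|x-x_j|^{-2}$, with Hardy's inequality for the test function and \eqref{eq.Hardy} for $\phi$. Since $w\,\partial_\alpha\phi\in H^1$, the function $\partial_\alpha\phi$ equals $R(z)$ applied to the right side. We conclude by \eqref{eq.CT} with $s=-1$, $\gamma=7/4$, $a=3/4$, and $k=0$.
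\end{proof}

\subsection{Functions of time}

For an integer $k\geq1$, let $\cA^k(B)$ be defined like $\cA(B)$, with $\Omega$ replaced by $\Omega_k=\{z\in\Omega:\Re z>k\}$. These spaces are quotients of $L^1(\Omega_k;B)$ by closed subspaces, hence complete. We have $\cA^1=\cA$, and the inclusions $\cA^{k+1}\subset\cA^k$ have norm at most one.

\begin{lemma}[The spaces $\cA^k$]\label{lem.time}
\leavevmode
\begin{enumerate}[(a),leftmargin=*]
\item A bounded linear or antilinear map between Banach spaces acts on $\cA^k$ with the same bound. A bounded bilinear or sesquilinear map sends $\cA^k\times\cA$ to $\cA^{k+1}$ with the same bound.
\item Every $f\in\cA(B)$ is continuous on $(-\infty,0]$ and bounded by its norm. For $t<0$ it is Gevrey of order $1/\beta$, and it tends to zero at $-\infty$ with all its derivatives. The statements for $t<0$ remain true if only $\hat f(z)/|z|$ is integrable.
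\item The translations $\tau_hf=f(\cdot-h)$, $h\geq0$, form a strongly continuous semigroup on $\cA(B)$, and $\tau_hf\to0$ as $h\to\infty$.
\item Let $f:(-\infty,T_1)\to B$ be Gevrey of order $s>1$ and vanish for $t\leq0$, where $T_1>0$. If $s<1/\beta$, then $f\in\cA_T(B)$ for all $T<T_1$. If $s=1/\beta$, this holds for small $T>0$. In both cases $\norm f_{\cA_T(B)}\to0$ as $T\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Omega_k$ is invariant under conjugation, and $\Omega_k+\Omega\subset\Omega_{k+1}$ because $|z+z'|^\beta\leq|z|^\beta+|z'|^\beta$. Products correspond to convolutions, which proves (a). Parts (b) and (c) follow from $|z^je^{zt}|\leq|z|^je^{-\sigma|t||z|^\beta}$ and dominated convergence.

For (d), we multiply by a Gevrey cut-off and assume that $f$ has compact support. Repeated integration by parts shows that $\tilde f(z)=\int e^{-zt}f(t)\,\rd t$ is $O(e^{-c|z|^{1/s}})$ for $\Re z\geq0$. For all large $\eta$, the curve
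\[
z=\eta+2\sigma\jp\omega^\beta+i\omega,\qquad\omega\in\R,
\]
lies in $\Omega$. For $t\leq T$ we may move the contour in $f(t)=(2\pi i)^{-1}\int_{i\R}e^{zt}\tilde f(z)\,\rd z$ to this curve, provided that $s<1/\beta$ or $2\sigma T<c$. Averaging over $\eta$ in an interval gives \eqref{eq.A}. The last claim follows from (c), since $\norm f_{\cA_{T'}}=\norm{\tau_{T-T'}f}_{\cA_T}$ and $\tau_Tf=0$. The same contour works for $e^{-t^2+i\omega_0t}$, whose transform is $\sqrt\pi e^{(z-i\omega_0)^2/4}$.
\end{proof}

The next proof follows the method of Bochner and Phillips \cite{BP42}.

\begin{lemma}[Wiener lemma]\label{lem.Wiener}
Let $\gB$ be a complex Banach algebra with unit and let $a\in\cA(\gB)$. If $1+a(t)$ is invertible for all $t\leq0$, then $(1+a)^{-1}-1\in\cA(\gB)$.
\end{lemma}

\begin{proof}
A non-zero character of $\cA(\C)$ has the form $f\mapsto\int_\Omega g\hat f$ with $g\in L^\infty(\Omega)$. If $\hat f=\bar\partial\eta$ with $\eta\in C_c^\infty(\Omega)$, then $f=0$. So $g$ is holomorphic. Multiplicativity means $g(z+z')=g(z)g(z')$, and hence $g(z)=e^{zt_0}$ on the connected set $\Omega$. Every ray with $|\arg z|<\pi/2$ eventually lies in $\Omega$, so the boundedness of $g$ forces $t_0$ to be real and non-positive. Thus every homomorphism $\cA(\C)\to\C$ is the evaluation at some $t_0\in[-\infty,0]$.

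Suppose that $1+a$ has no left inverse in the Banach algebra $\mathfrak C=\gB\oplus\cA(\gB)$. Then it lies in a maximal left ideal $\mathfrak J$. By Schur's lemma and the Gelfand--Mazur theorem, the central subalgebra $\cA(\C)$ acts by scalars on the irreducible module $\mathfrak C/\mathfrak J$. By the above, it acts by evaluation at some $t_0\in[-\infty,0]$. Finite sums $\sum f_jb_j$ with $f_j\in\cA(\C)$ and $b_j\in\gB$ are dense in $\cA(\gB)$, so $1+a$ acts like the invertible constant $1+a(t_0)$. But it annihilates the class of $1$, a contradiction. The right inverse is obtained in the same way.
\end{proof}

We put $\delta_k=\sigma^{-1}k^{7/8-\beta}$, which tends to zero as $k\to\infty$, and
\[
\cR f(t)=\int_\Omega e^{zt}R(z)\hat f(z)\,\rd^2z,\qquad\cS f(t)=\int_\Omega e^{zt}S(z)\hat f(z)\,\rd^2z .
\]

\begin{lemma}[Solution operators]\label{lem.solution}
For $0\leq a\leq2$, the operators
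\[
\cR:\cA^k(\sS)\to\cA^k(\sW),\qquad\cS:\cA^k(H^{-2,a})\to\cA^k(H^{7/4,a})
\]
are well defined and have norm at most $C\delta_k$. For $t<0$, the functions $\phi=\cR f$ and $m=\cS f$ are Gevrey of order $1/\beta$ with values in $H^{2,0}$ and $H^{2,a}$, respectively. They are the unique solutions in $C^2((-\infty,0);H^{2,0})$ of
\[
(\partial_t+i\tilde\cH)\phi=f,\qquad(\partial_t^2+L^2)m=f
\]
that tend to zero at $-\infty$ together with their first derivative. In particular, $\cS$ is an isometry from the real elements of $\cA(\sF)$ onto $\cD$.
\end{lemma}

\begin{proof}
The resolvents are norm continuous in $z$ by the resolvent identity. The bounds and the regularity follow from Lemmas~\ref{lem.resolvent} and \ref{lem.time}(b). The homogeneous equations conserve $\norm{w\phi}_2$ and $\int\rho_0(|\partial_tm|^2+|Lm|^2)$, respectively, which gives uniqueness. Uniqueness shows that $\cR f$ and $\cS f$ do not depend on the choice of $\hat f$, and that $\cS$ preserves real functions. Finally, $z^2\int\rho_0S(z)f=\int\rho_0f$, so $\cS$ preserves the constraint.
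\end{proof}

\subsection{The direct problem}

\begin{proof}[Proof of Theorem~\ref{thm.main}(i)]
Let $V\in\cX$ and set
\[
\phi=\sum_{k\geq1}(-i\cR\cM_V)^k\Phi_0 .
\]
By Lemmas~\ref{lem.force}, \ref{lem.time}(a), and \ref{lem.solution}, the $k$-th term lies in $\cA^k(\sW)$ and has norm at most $(C\norm V_\cX)^k\delta_1\cdots\delta_k$. The series therefore converges in $\cA(\sW)$ for every $V$ and is real-analytic in $V$. With $\Phi=\Phi_0+\phi$ we have $\phi=-i\cR\cM_V\Phi$. So $\Phi$ is smooth for $t<0$ with values in $H^{2,0}$, and $e^{-iEt}w\Phi$ solves \eqref{eq.SE}. The solution is unique in $L^2(\R^3;\gh)$ by conservation of the norm, and is therefore antisymmetric.

The function $m=m_V=2\Re(\Phi_0,\phi)+|\phi|^2$ belongs to $\cA(H^{7/4,0})$. By \eqref{eq.force} and the uniqueness in Lemma~\ref{lem.solution}, $m=\cS\cF(V)$ with
\begin{equation}\label{eq.F}
\cF(V)=-2LV+\dv\big(2m\nabla V+2G(\Phi_0,\phi)+G(\phi)-mG_0\big).
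\end{equation}
By Lemmas~\ref{lem.elliptic} and \ref{lem.force}, all terms are in $\cA(\sF)$, except that at first we only know $m\nabla V\in\cA(H^{-1,3/4})$. This is enough to conclude that $m=\cS\cF(V)\in\cA(H^{7/4,3/4})$. Then $m\nabla V\in\cA(H^{-1,3/2})$, so that $\cF(V)\in\cA(\sF)$ and $m\in\cD$. In each step we have composed analytic maps with bounded linear or bilinear ones, so $\cF:\cX\to\cA(\sF)$ is real-analytic. The continuity of $m$ follows from the embedding $\cD\subset\cA(H^{7/4,5/4})$.
\end{proof}

\subsection{The linearized problem}

In this subsection, potentials and elements of $\cA^k(\sF)$ are real. The embedding just mentioned shows that $m_V$ tends to zero as $|x|+|t|\to\infty$ and depends continuously on $V$ in the supremum norm. Hence $\inf(1+m_V)>0$ for $V\in\cU$, and $\cU$ is open.

\begin{lemma}[Invertibility of the derivative]\label{lem.derivative}
If $\sigma$ is large enough, then $\cF'(V):\cX\to\cA(\sF)$ is an isomorphism for every $V\in\cU$.
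\end{lemma}

\begin{proof}
Let $v\in\cA^k(\sV^\perp)$, with norm $\norm v$ in this space, and let a dot denote the derivative in the direction $v$. Then
\begin{equation}\label{eq.dotphi}
\dot\phi=\sum_{j\geq0}(-i\cR\cM_V)^j(-i\cR)\cM_v\Phi,\qquad\dot m=2\Re(\Phi,\dot\phi).
\end{equation}
With $n=1+m_V$, we get from \eqref{eq.F}
\begin{equation}\label{eq.DF}
\cF'(V)v=-2L_nv+\cK_Vv,\qquad\cK_Vv=\dv\big(2\dot m\nabla V+2G(\Phi,\dot\phi)-\dot mG_0\big).
\end{equation}
By \eqref{eq.dotphi}, the norms of $\dot\phi$ in $\cA^k(\sW)$ and of $\dot m$ in $\cA^k(H^{7/4,0})$ are at most $C_V\delta_k\norm v$, where $C_V$ does not depend on $k$. Hence $\cF'(V)v$ has norm at most $C_V\norm v$ in $\cA^k(H^{-2,3/4})$. Then $\dot m=\cS\cF'(V)v$ has norm at most $C_V\delta_k\norm v$ in $\cA^k(H^{7/4,3/4})$. Inserting this in \eqref{eq.DF} gives
\begin{equation}\label{eq.K}
\norm{\cK_V}_{\cA^k(\sV^\perp)\to\cA^k(\sF)}\leq C_V\delta_k .
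\end{equation}

\smallskip\noindent
\underline{The case $V=0$:} Here the constant in \eqref{eq.K} does not depend on $\sigma$, and $\delta_k\leq1/\sigma$. Since $L:\sV^\perp\to\sF$ is an isomorphism, we can fix $\sigma_0$ such that, for $\sigma\geq\sigma_0$, the operator $D_0=\cF'(0)$ is an isomorphism from $\cA^k(\sV^\perp)$ onto $\cA^k(\sF)$ for all $k$. No further condition on $\sigma$ will be imposed.

\smallskip\noindent
\underline{Large $k$:} Let $V\in\cU$, and let $\gB$ be the algebra of bounded operators on $\sV^\perp$. The map $m\mapsto L^{-1}\dv(m\nabla\,\cdot\,)$ is bounded from $H^{7/4,5/4}$ to $\gB$. So $L^{-1}L_{n(t)}=1+a(t)$ with $a\in\cA(\gB)$, and this operator is invertible for each $t\leq0$ by Lemma~\ref{lem.elliptic}. By Lemmas~\ref{lem.Wiener} and \ref{lem.time}(a), $L_n^{-1}$ is bounded from $\cA^k(\sF)$ to $\cA^k(\sV^\perp)$, uniformly in $k$. In view of \eqref{eq.K}, there is a $k$, depending on $V$, such that
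\begin{equation}\label{eq.large.k}
\cF'(V):\cA^k(\sV^\perp)\to\cA^k(\sF)\quad\text{is bijective.}
\end{equation}

\smallskip\noindent
\underline{Descent to $k=1$:} Let $P=\cF'(V)-D_0$. By \eqref{eq.dotphi} and \eqref{eq.DF}, every term of $Pv$ contains, besides $v$, at least one factor $V$, $\phi$, or $m_V$. Thus $P$ maps $\cA^j(\sV^\perp)$ to $\cA^{j+1}(\sF)$ for every $j$. If $v\in\cX$ and $\cF'(V)v=0$, then $v=(-D_0^{-1}P)^kv\in\cA^k(\sV^\perp)$, so $v=0$ by \eqref{eq.large.k}. If $f\in\cA(\sF)$, then
\[
f-\cF'(V)\sum_{j=0}^{k-1}(-D_0^{-1}P)^jD_0^{-1}f=(-PD_0^{-1})^kf\in\cA^k(\sF),
\]
so $f$ is in the range by \eqref{eq.large.k}. The inverse is bounded by the open mapping theorem.
\end{proof}

\subsection{Final steps in the proof of Theorem \ref{thm.main}}

\begin{proof}[Proof of Theorem~\ref{thm.main}(ii) and (iii)]
By Lemma~\ref{lem.derivative} and the analytic inverse function theorem, $V\mapsto m_V=\cS\cF(V)$ is a local real-analytic diffeomorphism at every point of the open set $\cU$. In particular, its image is open.

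To prove injectivity, let $V_1,V_2\in\cU$ have the same density. The problem for $\Phi$ is invariant under time translations, so $\tau_hV_1$ and $\tau_hV_2$ belong to $\cU$ and have the same density for every $h\geq0$. Consider
\[
\{h\geq0\ :\ \tau_hV_1=\tau_hV_2\}.
\]
By Lemma~\ref{lem.time}(c) this set is closed. By the same lemma and local injectivity it is open in $[0,\infty)$. It contains all large $h$, because both translates tend to $0\in\cU$. Hence it contains $h=0$, that is, $V_1=V_2$. For (iii), apply injectivity to $\tau_{-t_0}V[m_1]$ and $\tau_{-t_0}V[m_2]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.inverse}]
Take $\beta=1/s$. By translation invariance, $\cU_{T'}$ and $\cO_{T'}$ contain balls around zero whose radii do not depend on $T'$. If $m\in G^s_T(\sD)$, then $(\partial_t^2+L^2)m\in G^s_T(\sF)$, so $m\in\cO_{T'}$ for small $T'$ by Lemma~\ref{lem.time}(d). The potential $V[m]$ is Gevrey of order $s$ by Lemma~\ref{lem.time}(b), and vanishes for $t\leq0$ by causality. The converse follows in the same way, using Lemma~\ref{lem.solution} for the regularity of $m_V$.

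For uniqueness, we use the theorem with $7/8<\beta<1/s$ instead. By Lemma~\ref{lem.time}(d), every potential in $G^s_{T'}(\sV^\perp)$ that produces the positive density $\rho_0(1+m)$ belongs to $\cU_{T''}$ for all $T''<T'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.KS}]
Let $m\in\cO$. The total potential is $V_0^{\rm KS}+V^{\rm KS}[m]+V-V[m]$. By Theorem~\ref{thm.main} for the non-interacting system, it produces the positive density $\rho_0(1+m)$ if and only if $V=V[m]$. By the theorem for the interacting system, this means $m=m_V$. The last two statements follow from the continuity of $V\mapsto m_V$ at zero and Lemma~\ref{lem.time}(d).
\end{proof}

\section{Ground states of atoms and molecules}\label{sec.ground}

We now prove Proposition~\ref{prop.regular}, using differential inequalities in the spirit of \cite{AHHM81}. We write $r=|x|$, $w=|\Psi_0(x)|$, $\zeta=Z-N+1$, and $H'=H'_0$. By the HVZ and Zhislin theorems, $E=E_N<E_{N-1}$ has finite multiplicity, and the spectrum of $H'$ below $E_{N-2}$ consists of infinitely many eigenvalues $E'_1<E'_2<\cdots$ of finite multiplicity, converging to $E_{N-2}$. The corresponding eigenfunctions decay exponentially in $H^2$; see \cite{RS78}. Let $P_j$ be the eigenprojections, and put
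\[
Q_j=1-\sum_{i\leq j}P_i,\qquad\kappa_j=\sqrt{E'_j-E},\qquad u_j=r^{\zeta/(2\kappa_j)-1}e^{-\kappa_jr},\qquad u_0=1 .
\]
Then $(-\Delta+\kappa_j^2-\zeta/r)u_j=O(r^{-2})u_j$ for $j\geq1$.

\subsection{Behavior at infinity}

From $\big||x-y|^{-1}-r^{-1}\big|\leq r^{-2}(|y|+|y|^2/|x-y|)$ and Hardy's inequality we get, in the operator norm of $\gh$,
\begin{equation}\label{eq.multipole}
\Big\|\Big(W(x)-\frac{N-1}r\Big)P_j\Big\|\leq\frac{C_j}{r^2},\qquad\norm{W(x)P_j}\leq C_j .
\end{equation}
We project the eigenvalue equation with $P_j$ and $Q_j$. Using $W\geq0$ and Kato's inequality in the second case, we find for large $r$
\begin{align}
(-\Delta+\kappa_j^2-\zeta/r)P_j\Psi_0&=O(r^{-2}w),\label{eq.P}\\
(-\Delta+\kappa_{j+1}^2-Z/r)|Q_j\Psi_0|&\leq C_jr^{-2}w .\label{eq.Q}
\end{align}

In the atomic case we need one more estimate. The functions $x\mapsto(\Theta,\Psi(x))$, with $\Theta\in\Ran P_i$ and $\Psi$ a ground state, span a finite-dimensional rotation-invariant space. So $P_i\Psi_0/u_i$ involves only finitely many spherical harmonics. By \eqref{eq.P}, each radial coefficient $a$ satisfies $(r^2u_i^2a')'=O(u_iw)$. If $w=O(u_i)$, then $a$ is bounded, which forces $r^2u_i^2a'\to0$. Integrating from infinity gives
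\begin{equation}\label{eq.ODE}
\Big|\partial_r\frac{P_i\Psi_0}{u_i}\Big|\leq\frac C{r^2}\sup_{r'\geq r}\frac{w(r')}{u_i(r')}.
\end{equation}

\begin{lemma}[Dominant channel]\label{lem.channel}
Suppose that $j=1$, or that we are in the atomic case and $w=o(u_{j-1})$. Then $w=O(u_j)$ and $|(1-P_j)\Psi_0|=O(u_j/r)$ at infinity. In the atomic case, $w/u_j$ has a limit.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ and large $R$, let $u=u_j+\varepsilon u_{j-1}$ and
\[
M=\sup_{r\geq R}\frac wu<\infty,\qquad C_R=\max_{r=R}\frac w{u_j}.
\]
The constants $c$ and $C$ below do not depend on $\varepsilon$ or $R$. The operator in \eqref{eq.Q} applied to $u$ gives at least $cu$. By the maximum principle,
\[
|Q_j\Psi_0|\leq(C_R+CMR^{-2})u\qquad\text{for }r\geq R .
\]
The operator in \eqref{eq.P} applied to $(2-r^{-1/2})u_j+\varepsilon u_{j-1}$ gives at least $cr^{-3/2}u$. By Kato's inequality and the maximum principle,
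\[
|P_j\Psi_0|\leq2(C_R+CMR^{-1/2})u .
\]
For $i<j$ we have $w=o(u_i)$, and $u/u_i$ is non-increasing for $r\geq R$. Integrating \eqref{eq.ODE} from infinity gives $|P_i\Psi_0|\leq CMr^{-1}u$. Altogether $M\leq3C_R+CMR^{-1/2}$. We fix $R$ large and let $\varepsilon\to0$. This proves $w=O(u_j)$, and $|P_i\Psi_0|=O(u_j/r)$ for $i<j$. Comparison with $r^{-2}u_j$ in \eqref{eq.Q} now gives $|Q_j\Psi_0|=O(r^{-2}u_j)$. The last claim follows from \eqref{eq.ODE} with $i=j$.
\end{proof}

\begin{lemma}[A criterion for regularity]\label{lem.criterion}
In the situation of Lemma~\ref{lem.channel}, suppose that $w>0$ on $\R^3$ and $w\geq cu_j$ for large $r$. Then $\Psi_0$ is regular, with $\kappa=\kappa_j$.
\end{lemma}

\begin{proof}
Let $u$ be smooth, positive, and equal to $u_j$ for $r\geq1$, and let $\Xi=\Psi_0/u$. By \eqref{eq.multipole},
\[
(\cH_0-E)(1-P_j)\Psi_0=-[W,P_j]\Psi_0=O(\jp x^{-2}u).
\]
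Lemma~\ref{lem.channel} and the elliptic estimate, localized in $x$, give $(1-P_j)\Xi\in H^{2,1}$.

Next, write $P_j\Xi=\sum_\alpha a_\alpha(x)\Theta_\alpha$ in a basis of $\Ran P_j$. Each $a=a_\alpha$ is bounded, and $f=-u^{-2}\nabla\cdot(u^2\nabla a)$ belongs to $H^{0,2}$ by \eqref{eq.P} and satisfies $\int u^2f=0$. Lemma~\ref{lem.elliptic} applies with $u^2$ in place of $\rho_0$ and $n=1$. It provides a solution in $\sV$, which differs from $a$ by a constant. Thus $\nabla a\in H^{-1,3/4}$. Using elliptic regularity twice in
\[
-\Delta\nabla a=\nabla(f+2\nabla\log u\cdot\nabla a),
\]
we get $\nabla a\in H^{1,3/4}$.

Since $\theta\leq C\min(\jp x,\jp Y)$, we have shown that $\theta\,\Xi\in H^{2,0}$ and $\nabla\Xi\in H^{1,3/4}$. Then $g=|\Xi|^2\geq c$ satisfies $g\in H^{2,0}$ and $\nabla g\in H^{1,3/4}$. As $\rho_0=Nu^2g$ and $\Phi_0=g^{-1/2}\Xi$, this gives \eqref{eq.regular}.
\end{proof}

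\subsection{Regularity of the ground state}

\begin{proof}[Proof of Proposition~\ref{prop.regular}(a)--(d)]
Case (b) is Lemma~\ref{lem.criterion} with $j=1$.

\smallskip\noindent
\underline{Case (a):} We verify (b). The ground state is a spin singlet with spatial part $\psi(x,y)>0$. Let $\Theta>0$ be the normalized one-electron ground state, and put $\ell(x)=\int\Theta(y)^2\log\psi(x,y)\,\rd y$. By Harnack's inequality \cite{AS82}, $\log\psi$ grows at most linearly. Testing the equation with $\eta^2/\psi$ for cut-off functions $\eta$ shows that the gradient of $\log\psi$ is uniformly locally in $L^2(\R^6)$. So $\ell$ is continuous and in $H^1_{\rm loc}$, and we may test the equation with $\eta(x)\Theta(y)^2/\psi$, where $\eta\geq0$. We have
\[
\begin{gathered}
2\Theta\nabla_y\Theta\cdot\nabla_y\log\psi-\Theta^2|\nabla_y\log\psi|^2\leq|\nabla_y\Theta|^2,\\
\int\Theta^2|\nabla_x\log\psi|^2\,\rd y\geq|\nabla\ell|^2 .
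\end{gathered}
\]
This gives $-\Delta\ell-|\nabla\ell|^2+\kappa_1^2+V_0+\Theta^2*|\cdot|^{-1}\geq0$. For large $r$, the function $e^\ell$ is thus a positive supersolution of $-\Delta+\kappa_1^2-\zeta/r+Cr^{-2}$, while $(1+r^{-1/2})u_1$ is a subsolution. Hence $e^\ell\geq cu_1$ there. By Jensen's inequality, $e^\ell\leq C\int\Theta\psi\,\rd y\leq Cw$.

\smallskip\noindent
\underline{Case (c):} The spherically averaged density of an exponentially decaying atomic ground state is positive for all $r\geq0$ \cite[Thm.~1.1]{FHHS06}, so $w>0$. We apply Lemma~\ref{lem.channel} for $j=1,2,\dots$, as long as the limit of $w/u_j$ is zero. Since $\kappa_j^2\to E_{N-2}-E_N$, the hypothesis forces a positive limit for some $j$. Then Lemma~\ref{lem.criterion} applies.

\smallskip\noindent
\underline{Case (d):} We verify (c). After scaling, $V_0=-1/r$ and $\lambda=1/Z$, and $\zeta$ becomes $1-\lambda(N-1)$. Suppose that (c) fails along a sequence $\lambda\to0$. Let $\nu$ be the principal quantum number of the outermost occupied shell at $\lambda=0$, and let $\kappa_*=1/(2\nu)$. At $\lambda=0$, the lowest eigenvalue of $H'-E$ is $\kappa_*^2$. Fix $k>\kappa_*$ with $k^2$ below the rest of the spectrum. Let $P$ be the spectral projection of $H'-E$ on $(-\infty,k^2]$, and let $Q=1-P$.

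For small $\lambda$, the number $k^2$ stays away from the spectrum. The projection $P$ is norm continuous in $\lambda$, and the functions in its range decay exponentially, uniformly in $\lambda$ \cite{CT73}. The multiplicity of $E$ is bounded, so we may assume that $d$ is fixed. Hence the constants in \eqref{eq.multipole}--\eqref{eq.ODE} are uniform for the projections that make up $P$, and for $Q$.

Since (c) fails, $M=\sup_{r\geq R}e^{kr}w$ is finite. As in the proof of Lemma~\ref{lem.channel}, for $r\geq R$,
\[
e^{kr}|P\Psi_0|\leq CMR^{-1},\qquad e^{kr}|Q\Psi_0|\leq e^{kR}\max_{|x|=R}|Q\Psi_0|+CMR^{-2}.
\]
So there is $R_0$, independent of $\lambda$, such that
\begin{equation}\label{eq.cone}
w(R)\leq2\max_{|x|=R}|Q\Psi_0(x)|\qquad\text{for all }R\geq R_0 .
\end{equation}
A subsequence of the $\Psi_0$ converges in $H^2$, hence uniformly in $x$, to a ground state for $\lambda=0$. The limit has a radial density and satisfies \eqref{eq.cone}. It has the form $\sum_\alpha\varphi_\alpha(x)\otimes\Theta_\alpha$, with hydrogen spin-orbitals $\varphi_\alpha$ from the shells up to $\nu$. The terms from the shell $\nu$ lie in $\Ran P$ and do not all vanish. Therefore $w\geq ce^{-\kappa_*r}$ for large $r$, whereas $Q\Psi_0$ involves only inner shells and decays at a larger exponential rate. This contradicts \eqref{eq.cone}.
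\end{proof}

\subsection{The Kohn--Sham initial state}

\begin{proof}[End of the proof of Proposition~\ref{prop.regular}]
For $N=2$ we take $V_0^{\rm KS}=\Delta w/w$ and occupy the orbital $w$ with both spins. Then $\Phi_0^{\rm KS}$ does not depend on $x$, and \eqref{eq.regular} holds.

Let $N\geq3$, with $\rho_0$ radial and satisfying the first condition in \eqref{eq.regular}. Let $K=\lceil N/2\rceil$ and $n_1=\dots=n_K=2$, except that $n_K=1$ if $N$ is odd. We minimize $\int\rho_0|\nabla u|^2$ over radial maps $u:\R^3\to\C^K$ with
\[
|u|=1,\qquad\mathcal G:=\int\rho_0\,uu^*=\operatorname{diag}(n_1,\dots,n_K).
\]
Here $u_j$ denotes the $j$-th component of $u$. Following Harriman \cite{Har81}, an admissible map is given by $u_j=(n_j/N)^{1/2}e^{2\pi ijF(r)}$ with $F(r)=N^{-1}\int_{|x|<r}\rho_0$. A minimizer exists by weak lower semicontinuity and dominated convergence, and it is continuous for $r>0$.

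Under variations $(u+\xi)/|u+\xi|$, with radial $\xi\in C_c^\infty(\R^3\setminus\{0\})$, the differential of $\mathcal G$ is onto the traceless Hermitian matrices. Otherwise there would be such a matrix, not zero, having $u(r)$ as an eigenvector for all $r$. By continuity $u$ would stay in one eigenspace, which is impossible since $\mathcal G$ is invertible. So there is a Hermitian Lagrange multiplier $\Lambda$ such that, with $\mu=r^2\rho_0$,
\begin{equation}\label{eq.EL}
-\mu^{-1}(\mu u')'+pu=\Lambda u,\qquad p=u^*\Lambda u-|u'|^2 .
\end{equation}
Since $\Re(u^*u')=0$, the derivative of $|\mu u'|$ is bounded by $\norm\Lambda\mu$. Hence $|\mu u'|$ has limits at $0$ and at $\infty$, and they vanish because $\int\mu|u'|^2\,\rd r<\infty$. By \eqref{eq.regular} and radial symmetry, $\mu'/\mu\to-2\kappa$. It follows that $|u'|\leq C\min(r,1)$. So $p$ is bounded, \eqref{eq.EL} holds across the origin, and $u\in H^{2,0}$.

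The vector $\varphi=\sqrt{\rho_0}\,u\in H^2$ solves $(-\Delta+V_0^{\rm KS})\varphi=\Lambda\varphi$ with $V_0^{\rm KS}=\Delta w/w+p\in H^{0,0}$. The symmetry of this operator gives $\Lambda\mathcal G=\mathcal G\Lambda$. After a unitary transformation commuting with $\mathcal G$, we may assume that $\Lambda=\operatorname{diag}(\Lambda_1,\dots,\Lambda_K)$. The $\varphi_j$ are then orthogonal radial eigenfunctions. Radial eigenvalues are simple, so the $\Lambda_j$ are distinct and we may take $u$ real. Occupying each orbital $\varphi_j/\sqrt{n_j}$ with $n_j$ electrons gives a Slater determinant $\Psi_0^{\rm KS}$, which is an eigenstate with density $\rho_0$. We have $\Phi_0^{\rm KS}=\sum_ju_j(x)\Theta_j$ with $\jp Y\Theta_j\in H^2$. It only remains to prove that $\nabla u\in H^{1,3/4}$.

By \eqref{eq.EL}, the bounded function $|u'|^2+u^*\Lambda u$ has derivative $-2(\mu'/\mu)|u'|^2$. Hence $u'\in L^2(1,\infty)$, and $u'\to0$ since $u''$ is bounded. Integrating \eqref{eq.EL} over $[r,r+1]$ shows that $\Lambda u-(u^*\Lambda u)u\to0$. So there is $k$ such that $p\to\Lambda_k$ and $u_j\to0$ for $j\neq k$. For these $j$,
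\[
u_j''-(2\kappa+o(1))u_j'+(\Lambda_j-\Lambda_k+o(1))u_j=0 .
\]
The limiting equation has no characteristic root on the imaginary axis. By the stability of exponential dichotomies \cite{Cop78}, the bounded solution $(u_j,u_j')$ decays exponentially. Then so does $u_k'$, because $|u|=1$, and so does $u''$, by \eqref{eq.EL}. This completes the proof.
\end{proof}

\end{document}
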